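\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dual}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Continuum many Lipschitz-free spaces]{Continuum many Lipschitz-free spaces over discrete metric spaces, and the complexity of their classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are continuum many mutually non-isomorphic Lipschitz-free spaces over countable complete discrete metric spaces, even among those whose dentability index exceeds a given countable ordinal. In fact, every Borel equivalence relation is Borel reducible to the isomorphism of these spaces. Continuum many classes already occur over convergent sequences and over proper uniformly discrete spaces, where the dentability index is constant. Over arbitrary separable metric spaces, isomorphism of free spaces is a complete analytic equivalence relation. We also prove that the spaces $\F(\ell_p)$, $1<p<\infty$, are mutually non-isomorphic, and that an infinite-dimensional free space need not contain its own countable $\ell_1$-sum.
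\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the Lipschitz-free spaces $\F(M)$ (free spaces for short) is to count their isomorphism classes and to measure how hard they are to classify. Uncountable families of mutually non-isomorphic separable free spaces come from \cite{HLP,Basset,BLP}. This article continues the work of Basset, Lancien and Proch\'azka \cite{BLP} and of Smith \cite{Smith1,Smith2}, which includes the following results.
\begin{itemize}
\item The dentability index $D(\F(M))$ takes arbitrarily large countable values on countable complete discrete metric spaces $M$. Hence their free spaces fall into at least $\aleph_1$ isomorphism classes \cite{BLP}.
\item A separable Banach space containing all these free spaces is isomorphically universal for separable Banach spaces \cite{Smith1}.
\item Isomorphism of separable free spaces is not a Borel relation \cite{Smith2}.
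\end{itemize}
An index with countable ordinal values separates at most $\aleph_1$ classes. Smith asked in \cite[Problem 3.9]{Smith2} whether there are continuum many classes, even if all separable metric spaces are allowed. Continuum is the largest possible number, because an infinite-dimensional separable free space is determined by a metric on the integers. We obtain the following.
\begin{itemize}
\item For every $\xi<\omega_1$ there are continuum many mutually non-isomorphic free spaces over countable complete discrete metric spaces, all of dentability index greater than $\xi$. More strongly, every Borel equivalence relation is Borel reducible to isomorphism within this class (Theorem~\ref{t:discrete}).
\item There are continuum many free spaces over convergent sequences, none of which embeds into another. The same holds over proper uniformly discrete spaces (Theorem~\ref{t:compact} and Corollary~\ref{c:compact}).
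\item Isomorphism of separable free spaces is a complete analytic equivalence relation (Theorem~\ref{t:analytic}). So it is exactly as complex as isomorphism of all separable Banach spaces, whose completeness is due to Ferenczi, Louveau and Rosendal \cite{FLR}.
\end{itemize}
We do not know whether the last statement holds within the countable complete discrete class (see Remark~\ref{r:open}).

Two independent tools lie behind these claims. The first is cotype. The recent preprint \cite{Cot} shows that free spaces over snowflaked metric spaces have finite cotype. In Section~\ref{s:compact} we combine an estimate of this kind with a lower bound for finite grids, in order to prescribe the cotype constants of a free space along a sparse sequence of dimensions. The resulting spaces do not contain their own $\ell_1$-sums. This settles a problem recorded in \cite[Section 4]{Mason1}.

The second tool, Proposition~\ref{p:obstruction}, prevents a reflexive space from being complemented in $\F(X)$. It shows in particular that $\F(\ell_p)$ and $\F(\ell_q)$ are not isomorphic for $1<q<p<\infty$. Its proof ends with a cut-off construction of Bourgain \cite{Bourgain}, which was brought to free spaces by Kochanek and Perneck\'a \cite{KP}. The closest earlier result is Mason's theorem that $\F(\R^n)$ has the Dunford--Pettis property \cite{Mason2}, proved by the same construction. In Section~\ref{s:reflexive} we apply this tool to spaces indexed by trees, following the scheme of \cite{FLR}. In Section~\ref{s:discrete} we pass to discrete spaces by a variant of Smith's version \cite{Smith1} of Bossard's reduction argument \cite{Bossard}.

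\section{Preliminaries}

\subsection{General notation}
Banach spaces are real, operators are bounded and linear, and $\cong$ denotes linear isomorphism. We write $\N=\{1,2,\dots\}$ and $\omega=\{0,1,\dots\}$. Independent uniform random signs are denoted by $\eps_1,\eps_2,\dots$. For a metric space $(M,d)$ and $0<\alpha<1$, the \emph{snowflake} $M^\alpha$ is $(M,d^\alpha)$. Products of two metric spaces carry the sum metric. The \emph{$\ell_1$-sum} of pointed metric spaces is their union with the base points identified, the distance between points of different summands being $d(x,0)+d(0,y)$.

The length of a sequence $s$ is $|s|$, and its restriction to the first $n$ terms is $s|n$. On the set $\omega^{\le\omega}$ of finite and infinite sequences of integers we use the complete ultrametric $d(s,t)=2^{-|s\wedge t|}$ for $s\ne t$, where $s\wedge t$ is the longest common initial segment. A \emph{tree} is a non-empty set of finite sequences closed under restriction. The set of infinite branches of a tree $\tau$ is $[\tau]$, and $\tau$ is \emph{well-founded} if $[\tau]=\emptyset$.

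\subsection{Lipschitz-free spaces}
We refer to \cite{Weaver} for the facts in this paragraph. The space $\F(M)$ is spanned by the evaluations $\delta(x)$, and its dual is $\Lip_0(M)$. For a Lipschitz function $g$ we write $\dual{g,\mu}$ for $\dual{g-g(0),\mu}$. Up to isometry, $\F(M)$ is unchanged by completing $M$, rescaling it, or moving the base point. The free space of an $\ell_1$-sum is the $\ell_1$-sum of the free spaces. If $0\in W\subset M$, then $\F(W)$ is a subspace of $\F(M)$, and it is complemented when $W$ is a Lipschitz retract. If $W$ is closed, then $\F(M)/\F(W)=\F(M/W)$, where $M/W$ is obtained by collapsing $W$ to a point; this quotient is complete when $M$ is. Finally, a finitely supported $\lambda\in\F(M)$ is a finite sum
\begin{equation}\label{e:molecules}
\lambda=\sum_i c_i\,\frac{\delta(x_i)-\delta(y_i)}{d(x_i,y_i)},\qquad x_i,y_i\in M,\quad c_i\ge0,\quad \sum_i c_i=\|\lambda\|.
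\end{equation}

We need three deeper results. For the definition of the dentability index $D$, see \cite{BLP}. It does not increase when passing to a subspace.

\begin{theorem}[{\cite[Theorem 3.1]{GK}}]\label{t:GK}
Every separable Banach space $X$ is isometric to a complemented subspace of $\F(X)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.3 and Corollary 2.7]{ANPP}}]\label{t:ANPP}
Let $M$ be complete. If $(\mu_n)$ is weakly null in $\F(M)$ and $\eta>0$, there is a compact $K\subset M$ such that $\operatorname{dist}(\mu_n,\F(K))\le\eta$ for all $n$. If $M$ is countable, then $\F(M)$ has the Schur property.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{BLP}}]\label{t:BLP}
For every $\xi<\omega_1$ there is a countable complete discrete metric space $D_\xi$ with $D(\F(D_\xi))>\xi$.
\end{theorem}

\subsection{Borel reducibility}
Our reference is \cite{Kechris}. Let $E,E'$ be equivalence relations on standard Borel spaces. Then $E$ is \emph{Borel reducible} to $E'$ if some Borel map $\theta$ satisfies $u\,E\,v\Leftrightarrow\theta(u)\,E'\,\theta(v)$. An analytic equivalence relation is \emph{complete analytic} if all analytic equivalence relations are Borel reducible to it. It suffices to test relations on $2^\omega$.

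As in \cite{Smith1,Smith2}, an infinite separable metric space is coded by the metric on $\omega$ obtained by enumerating a dense subset. On the Polish space of metrics on $\omega$, the relation $\F(\omega,d)\cong\F(\omega,d')$ is analytic, by \cite[Proposition 3.1]{Smith1} and \cite{Bossard}. A family of spaces is called \emph{Borel} if the codes can be chosen to depend on the parameter in a Borel way. This holds for a family of infinite subsets of one countable metric space whenever membership of each point is a Borel condition on the parameter.

We will use the normal form of Louveau and Rosendal.

\begin{theorem}[{\cite[Theorem 2.4]{LR}}]\label{t:LR}
For every analytic equivalence relation $E$ on $2^\omega$ there is a tree $\mathcal T$ on $2\times2\times\omega$ such that:
\begin{enumerate}
\item $u\,E\,v$ if and only if some $\beta\in\omega^\omega$ satisfies $(u|n,v|n,\beta|n)\in\mathcal T$ for all $n$;
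\item $(a,a,s)\in\mathcal T$ whenever $|a|=|s|$;
\item if $(a,b,s),(b,c,s')\in\mathcal T$, then $(a,c,s+s')\in\mathcal T$, the sum being taken coordinatewise.
\end{enumerate}
\end{theorem}

\section{Compact and uniformly discrete metric spaces}\label{s:compact}

Put $\Omega=\prod_{k\in\N}\{0,\dots,k\}$. This section is devoted to the following result.

\begin{theorem}\label{t:compact}
There are Borel families $(K_a)_{a\in\Omega}$ and $(U_a)_{a\in\Omega}$ of metric spaces with the following properties. Each $K_a$ is a convergent sequence together with its limit. Each $U_a$ is uniformly discrete and has finite balls. The spaces $\F(K_a)$ and $\F(U_a)$ are isometric to the same space $Z_a$, and:
\begin{enumerate}
\item if $\sup_k|a_k-b_k|<\infty$, then $Z_a\cong Z_b$;
\item if $\sup_k(a_k-b_k)=\infty$, then $Z_a$ does not embed linearly into $Z_b^{**}$;
\item the space $\ell_1(Z_a)$ does not embed linearly into $Z_a$.
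\end{enumerate}
\end{theorem}

\subsection{Cotype estimates}
For a Banach space $X$, let $\kappa_N(X)$ be the least $\kappa$ such that
\[
\sum_{i=1}^N\|x_i\|\le\kappa\sqrt N\;\E\Big\|\sum_{i=1}^N\eps_ix_i\Big\|\qquad(x_1,\dots,x_N\in X).
\]
If $X$ embeds into $Y$ with distortion $C$, then $\kappa_N(X)\le C\kappa_N(Y)$. The value of $\kappa_N$ on an $\ell_1$-sum is the supremum of its values on the summands. Khintchine's inequality therefore gives $\kappa_N(\ell_1)\le2$. Local reflexivity gives $\kappa_N(X^{**})=\kappa_N(X)$.

As mentioned above, finite cotype for snowflakes was established in \cite{Cot}, and we claim no priority for the next proposition. We include a proof, based on the classical complex Riesz products, because we need a constant that stays bounded as $\alpha\to0$.

\begin{proposition}\label{p:cotype}
Let $(M,d)$ be a metric space, $0<\alpha<1$ and $q=2/(1-\alpha)$. For all $\mu_1,\dots,\mu_N\in\F(M^\alpha)$,
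\[
\Big(\sum_{k=1}^N\|\mu_k\|^q\Big)^{1/q}\le\frac{20}{1-\alpha}\,\E\Big\|\sum_{k=1}^N\eps_k\mu_k\Big\|.
\]
In particular, $\kappa_N(\F(M^\alpha))\le\frac{20}{1-\alpha}N^{\alpha/2}$.
\end{proposition}

\begin{proof}
We may assume that no $\mu_k$ is zero. Let $q'=2/(1+\alpha)$. Choose $a_k>0$ with $\sum_k a_k^{q'}=1$ and $\sum_k a_k\|\mu_k\|=(\sum_k\|\mu_k\|^q)^{1/q}$. Choose also norm-one functions $f_k\in\Lip_0(M^\alpha)$ with $\dual{f_k,\mu_k}=\|\mu_k\|$. In this proof, $\Lip$ denotes the Lipschitz constant for $d$.

For $t>0$ set $f_{k,t}(x)=\inf_y\{f_k(y)+t^{\alpha-1}d(x,y)\}$. Since $s^\alpha\le t^\alpha+t^{\alpha-1}s$ for $s\ge0$, we have
\begin{equation}\label{e:infconv}
0\le f_k-f_{k,t}\le t^\alpha,\qquad \Lip(f_{k,t})\le t^{\alpha-1}.
\end{equation}
Let $\lambda=2^{1/\alpha}$. For $j\in\mathbb Z$ put
\[
t(k,j)=a_k^{-1/(1+\alpha)}\lambda^j,\qquad v_{k,j}=2^{-j-1}a_k\big(f_{k,t(k,j)}-f_{k,t(k,j+1)}\big).
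\]
By \eqref{e:infconv}, $v_{k,j}^2\le a_k^{q'}$ and $\Lip(v_{k,j})\le a_k^{q'}\lambda^{-j}$. Define
\[
R_j(\eps,x)=\operatorname{Im}\prod_{k=1}^N\big(1+\mathrm i\,\eps_kv_{k,j}(x)\big).
\]
Every partial product has modulus at most $\exp(\frac12\sum_kv_{k,j}^2)\le\sqrt e$. Changing one factor at a time, we obtain
\[
|R_j(\eps,x)-R_j(\eps,y)|\le\sqrt e\,\min\{2,\lambda^{-j}d(x,y)\}.
\]
Moreover $\E[\eps_kR_j(\eps,x)]=v_{k,j}(x)$.

Now let $G_\eps(x)=\sum_{j\in\mathbb Z}2^{j+1}(R_j(\eps,x)-R_j(\eps,0))$. Given $s=d(x,y)>0$, we sum separately over $2^j\le s^\alpha$ and over $2^j>s^\alpha$. This shows that the series converges and that
\[
|G_\eps(x)-G_\eps(y)|\le\sqrt e\Big(8+\frac{2}{1-2^{1-1/\alpha}}\Big)s^\alpha\le\frac{20}{1-\alpha}\,s^\alpha.
\]
For the last step, $(1-e^{-r})^{-1}\le1+1/r$ gives $(1-2^{1-1/\alpha})^{-1}\le\frac{3}{2(1-\alpha)}$. The series for $\E[\eps_kG_\eps]$ telescopes, and by \eqref{e:infconv} its sum is $a_kf_k$. Hence
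\[
\sum_ka_k\|\mu_k\|=\E\Big\langle G_\eps,\sum_k\eps_k\mu_k\Big\rangle\le\frac{20}{1-\alpha}\,\E\Big\|\sum_k\eps_k\mu_k\Big\|.
\]
The bound on $\kappa_N$ follows from H\"older's inequality.
\end{proof}

For $m\ge2$, let $Q_m=\{0,\dots,m-1\}^{m^2}$ with the supremum metric. The vectors used in the next proof are a discrete form of the lifting in \cite{GK}.

\begin{lemma}\label{l:grid}
Let $0<\alpha<1$. Then $\kappa_N(\F(Q_m^\alpha))\le2m^\alpha$ for every $N$, and $\kappa_{m^2}(\F(Q_m^\alpha))\ge m^\alpha/8$.
\end{lemma}

\begin{proof}
Non-zero distances in $Q_m^\alpha$ lie in $[1,m^\alpha]$, and the free space of a $\{0,1\}$-valued metric on a finite set is isometric to a subspace of $\ell_1$. This gives the upper bound.

Let $N=m^2$. Let $V=(V_1,\dots,V_N)$ have independent coordinates with density $\rho(s)=2\sin^2(\pi s)$ on $[0,1]$, and put $\zeta_i=-\rho'(V_i)/\rho(V_i)$. The $\zeta_i$ are independent and centered, with $\E\zeta_i^2=4\pi^2$. Integration by parts gives $\E[\zeta_ig(V)]=\E[\partial_ig(V)]$ for every Lipschitz $g$. Define
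\[
\mu_i=\E\big[\zeta_i\,\delta(\lfloor mV\rfloor)\big]\in\F(Q_m^\alpha),
\]
where the integer part is taken coordinatewise. The function $x\mapsto m^{\alpha-1}x_i$ is $1$-Lipschitz on $Q_m^\alpha$. Therefore
\[
\|\mu_i\|\ge m^{\alpha-1}\,\E\big[\zeta_i\lfloor mV_i\rfloor\big]=m^{\alpha-1}\sum_{l=1}^{m-1}\rho(l/m)=m^\alpha .
\]
Now let $f$ be $1$-Lipschitz on $Q_m^\alpha$. It is also $1$-Lipschitz on $Q_m$, so it extends to a $1$-Lipschitz function on $\ell_\infty^N$. The function $g(z)=f(mz)$ satisfies $\sum_i|\partial_ig|\le m$ almost everywhere, and $|g(z)-f(\lfloor mz\rfloor)|\le1$. So for every fixed choice of signs,
\[
\Big\langle f,\sum_i\eps_i\mu_i\Big\rangle\le m+\E\Big|\sum_i\eps_i\zeta_i\Big|\le m+2\pi\sqrt N\le8m.
\]
It follows that $\kappa_N(\F(Q_m^\alpha))\ge Nm^\alpha/(8m\sqrt N)=m^\alpha/8$.
\end{proof}

\subsection{Construction of the spaces}
Set $n_0=1$. For $k\in\N$ and $0\le l\le k$, let
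\[
n_k=2(k^2+k)n_{k-1},\qquad m_k=2^{n_k},\qquad \alpha(k,l)=\frac{k^2+l}{n_k},\qquad Q_{k,l}=Q_{m_k}^{\alpha(k,l)}.
\]
Note that $\alpha(k,l)\le1/(2n_{k-1})\le1/2$ and $m_k^{\alpha(k,l)}=2^{k^2+l}$. In particular, the non-zero distances of $Q_{k,l}$ lie in $[1,2^{k^2+k}]$.

For $a\in\Omega$, let $K_a$ be the $\ell_1$-sum of the spaces $Q_{k,a_k}$ rescaled by $2^{-k^2-2k}$. Let $U_a$ be their $\ell_1$-sum when they are rescaled by $k$ instead. These spaces have the metric properties stated in Theorem~\ref{t:compact}, and their distances depend continuously on $a$. Both have the free space $Z_a=(\sum_k\F(Q_{k,a_k}))_{\ell_1}$.

\begin{proof}[Proof of Theorem~\ref{t:compact}]
The identity from $Q_{k,l}$ to $Q_{k,l'}$ is $2^{|l-l'|}$-Lipschitz. This proves (1).

Fix $k$ and let $N=m_k^2$. We claim that
\begin{equation}\label{e:others}
\kappa_N(\F(Q_{j,l}))\le80\cdot2^{k^2-k}\qquad\text{whenever }j\ne k.
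\end{equation}
For $j<k$, Lemma~\ref{l:grid} gives the bound $2\cdot2^{j^2+j}\le2\cdot2^{k^2-k}$. For $j>k$, Proposition~\ref{p:cotype} gives the bound $40\,m_k^{\alpha(j,l)}\le80$. Applying Lemma~\ref{l:grid} to the $k$-th summand as well, we get
\[
\tfrac18\,2^{k^2+a_k}\le\kappa_N(Z_a)\le80\cdot2^{k^2+a_k}.
\]
So an embedding of $Z_a$ into $Z_b^{**}$ with distortion $C$ forces $2^{a_k-b_k}\le640\,C$ for all $k$. This proves (2).

For (3), suppose that $J:\ell_1(Z_a)\to Z_a$ is an embedding with distortion $C$. Let $P$ be the canonical projection of $Z_a$ onto $H=\F(Q_{k,a_k})$. Let $\iota_i$ embed $H$ canonically into the $i$-th summand of $\ell_1(Z_a)$. The operators $PJ\iota_i$ act on the finite-dimensional space $H$, so they are linearly dependent. Choose a finitely supported $(c_i)$ with $\sum|c_i|=1$ and $\sum c_iPJ\iota_i=0$. Then $\sum c_i\iota_i$ is an isometry, and $J$ maps its range into $\ker P$. By \eqref{e:others} and Lemma~\ref{l:grid}, $2^{k^2}/8\le80\,C\,2^{k^2-k}$. This is false for large $k$.
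\end{proof}

\subsection{Applications}

\begin{corollary}\label{c:compact}
There are continuum many countable compact metric spaces, each with one accumulation point, whose free spaces do not embed into one another and whose spaces $\Lip_0$ are mutually non-isomorphic. The same is true of proper uniformly discrete metric spaces.
\end{corollary}

\begin{proof}
Take a family of continuum many infinite subsets $A\subset\N$ with pairwise finite intersections, and apply Theorem~\ref{t:compact}(2) to the points $(k\one_A(k))_k$ of $\Omega$. For the spaces $\Lip_0$, note that $Z_a^*\cong Z_b^*$ implies $Z_a^{**}\cong Z_b^{**}$.
\end{proof}

\begin{remark}
All the spaces $Z_a$ have dentability index $\omega^2$, by \cite[Section 3]{BLP}. The relation $\sup_k|a_k-b_k|<\infty$ is complete among $K_\sigma$ equivalence relations \cite{Rosendal}. So Theorem~\ref{t:compact} reduces every such relation, and in particular eventual equality $E_0$, to isomorphism of free spaces in either class. Compare with \cite[Problem 3.8]{Smith2}.
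\end{remark}

\section{Reflexive Banach spaces}\label{s:reflexive}

Our aim here is to determine the complexity of isomorphism for separable free spaces.

\begin{theorem}\label{t:analytic}
For every analytic equivalence relation $E$ on $2^\omega$ there is a Borel family $(X_u)_{u\in2^\omega}$ of reflexive Banach spaces with unconditional bases such that
\[
u\,E\,v\iff\F(X_u)\cong\F(X_v).
\]
Hence isomorphism of separable free spaces is a complete analytic equivalence relation.
\end{theorem}

\subsection{An obstruction to complementation}
The factor $T$ and the countable remainder in the next statement are needed only in Section~\ref{s:discrete}.

\begin{proposition}\label{p:obstruction}
Let $X$ and $Y$ be infinite-dimensional reflexive spaces with normalized $1$-unconditional bases, and let $(e_n^*)$ be the coordinate functionals of the basis $(e_n)$ of $Y$. Assume that
\begin{equation}\label{e:H}
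\lim_n\|B^*e_n^*\|=0\qquad\text{for every operator }B:X\to Y.
\end{equation}
Let $T\subset\omega^\omega$ be closed and non-empty. Let $M$ be a complete metric space that contains $W=X\times T$, with $M\setminus W$ countable. Then $Y$ is not isomorphic to a complemented subspace of $\F(M)$.
\end{proposition}

\begin{proof}
Take the base point in $W$. Suppose that $U:Y\to\F(M)$ and $R:\F(M)\to Y$ satisfy $RU=\mathrm{Id}_Y$ and $\|R\|\le1$. For $w\in W$ put $f_n(w)=\dual{e_n^*,R\delta(w)}$. Then $f_n\to0$ pointwise, and for finitely supported scalars $(c_n)$,
\begin{equation}\label{e:dom}
\Lip\Big(\sum c_nf_n\Big)\le\Big\|\sum c_ne_n^*\Big\|.
\end{equation}

\emph{Step 1: a measure on a compact set.}
The sequence $(Ue_n)$ is weakly null. By Theorem~\ref{t:ANPP}, $\F(M)/\F(W)=\F(M/W)$ has the Schur property. So there are $\mu_n\in\F(W)$ with $\|\mu_n-Ue_n\|\to0$. The sequence $(\mu_n)$ is weakly null, and $\dual{f_n,\mu_n}\to1$. The same theorem provides a compact set $K\subset W$ containing $0$, and finitely supported $\lambda_n\in\F(K)$, such that $\|\lambda_n-\mu_n\|\le1/10$. Below, $\|\cdot\|_\infty$ is the supremum norm on $K$. By equicontinuity, $\|f_n\|_\infty\to0$.

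Let $\Lambda=1+\sup_n\|\lambda_n\|$. Represent $\lambda_n$ as in \eqref{e:molecules}, using points of $K$, and let $\nu_n$ be the positive measure that puts mass $c_i$ at $x_i$ for each $i$. The identity
\[
\varphi(x)g(x)-\varphi(y)g(y)=\varphi(x)\big(g(x)-g(y)\big)+g(y)\big(\varphi(x)-\varphi(y)\big)
\]
shows that, for Lipschitz functions $\varphi,g$ on $K$,
\begin{equation}\label{e:leibniz}
|\dual{\varphi g,\lambda_n}|\le\Lip(g)\int|\varphi|\,d\nu_n+\Lambda\|g\|_\infty\Lip(\varphi).
\end{equation}
Fix an infinite set $I$ of indices along which $\dual{f_n,\lambda_n}>4/5$ and $(\nu_n)$ converges weak$^*$ in $C(K)^*$ to a measure $\nu$.

\emph{Step 2: smoothing.}
We construct, for $n\in I$, $1$-Lipschitz functions $g_n:W\to\R$ and Lipschitz functions $\ell_n:W\to[0,1]$ such that:
\begin{enumerate}
\item[(a)] $\dual{g_n,\lambda_n}>4/5$, $\|g_n\|_\infty\to0$ and $\int\ell_n\,d\nu\to0$;
\item[(b)] for each $n$ and $\eta>0$ there is $r>0$ such that $d(w,w')\le r$ implies $|g_n(w)-g_n(w')|\le(\ell_n(w)+\eta)\,d(w,w')$.
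\end{enumerate}
Let $P_j$ be the basis projections of $X$. Let $\rho_j$ be a smooth probability density on $P_jX$ supported in the ball of radius $1/j$. For $\beta\in T$, choose $\pi_j\beta\in T$ extending $\beta|j$ and depending only on $\beta|j$. The map $\pi_j$ is $1$-Lipschitz. Put
\[
f_n^j(x,\beta)=\int_{P_jX}f_n(P_jx+z,\pi_j\beta)\,\rho_j(z)\,dz.
\]
This operation is linear and does not increase Lipschitz constants, and $f_n^j\to f_n$ uniformly on $K$ as $j\to\infty$. Let $\nabla f_n^j:W\to B_{X^*}$ be the derivative in $x$. It is Lipschitz in $x$, uniformly in $\beta$, and it depends on $\beta$ only through $\beta|j$. Hence it is Lipschitz on $W$.

The space $L_2(\nu;X^*)$ is reflexive. After passing to a subsequence in $j$, we may assume that $\nabla f_n^j$ converges weakly in this space to some $V_n$, for every $n$. By \eqref{e:dom}, $\|\sum c_n\nabla f_n^j(w)\|\le\|\sum c_ne_n^*\|$ for all $w$. Such a pointwise bound defines a closed convex subset of $L_2(\nu;X^*)$, so it passes to weak limits. Using rational coefficients, we see that for $\nu$-almost every $w$ the map $e_n^*\mapsto V_n(w)$ extends to a contraction from $Y^*$ to $X^*$. By reflexivity this contraction is an adjoint, and \eqref{e:H} gives $\|V_n(w)\|\to0$. By dominated convergence, $V_n\to0$ in $L_2(\nu;X^*)$.

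For $n\in I$ choose $j_n$ such that $\|f_n^j-f_n\|_\infty\le1/n$ and $\dual{f_n^j,\lambda_n}>4/5$ for all $j\ge j_n$. By Mazur's theorem, some finite convex combination $g_n$ of the functions $f_n^j$, $j\ge j_n$, satisfies $\|\nabla g_n-V_n\|_{L_2(\nu;X^*)}\le1/n$. Set $\ell_n(w)=\|\nabla g_n(w)\|$. Then (a) holds. Property (b) holds because $\nabla g_n$ is Lipschitz and $g_n(x,\beta)$ depends on $\beta$ only through an initial segment of fixed length.

\emph{Step 3: Bourgain's cut-off construction.}
We now work on $K$. Let $\eta_k=2^{-k}/100$ and $r_0=1$. We choose inductively $n_1<n_2<\cdots$ in $I$ and $r_0\ge r_1\ge\dots>0$, and we write
\[
\psi_k=\min\{1,\ell_{n_k}/\eta_k\},\qquad\varphi_k=1-\max_{j<k}\psi_j,\qquad h_k=\varphi_kg_{n_k},
\]
with $\varphi_1=1$. The index $n_k$ is taken so large that
\begin{gather*}
\int\ell_{n_k}\,d\nu\le\eta_k^2,\qquad\int(1-\varphi_k)\,d\nu_{n_k}\le\frac1{100},\\
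\Lambda\|g_{n_k}\|_\infty\Lip(\varphi_k)\le\eta_k,\qquad2\|g_{n_k}\|_\infty\le\eta_kr_{k-1},\\
|\dual{h_k,\lambda_{n_j}}|\le\eta_k\quad\text{for all }j<k.
\end{gather*}
The second requirement can be met because $\int(1-\varphi_k)\,d\nu\le\sum_{j<k}\eta_j<1/100$. The others follow from (a) and the finiteness of the supports. We then choose $r_k\le r_{k-1}$ by applying (b) to $n_k$ and $\eta_k$. By \eqref{e:leibniz},
\begin{equation}\label{e:diag}
\dual{h_k,\lambda_{n_k}}\ge\tfrac45-\tfrac1{100}-\eta_k.
\end{equation}

Let $w\ne w'$ in $K$ and $s=d(w,w')$. We have
\[
|h_k(w)-h_k(w')|\le A_k+\eta_ks,\qquad\text{where }A_k=\varphi_k(w)\,|g_{n_k}(w)-g_{n_k}(w')|.
\]
Let $k_0$ be the first $k$ such that $\psi_k(w)=1$ or $s>r_k$, with $k_0=\infty$ if there is none. For $k<k_0$, (b) gives $A_k\le2\eta_ks$. For $k=k_0$ we have $A_k\le s$. For $k>k_0$, either $\varphi_k(w)=0$, or $s>r_{k-1}$ and then $A_k\le\eta_ks$. Consequently $\sum_k|h_k(w)-h_k(w')|\le2s$.

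Choose signs $\theta_k$ inductively so that $\theta_k\sum_{j<k}\theta_j\dual{h_j,\lambda_{n_k}}\ge0$. The series $G=\sum_k\theta_kh_k$ converges uniformly to a $2$-Lipschitz function on $K$. By \eqref{e:diag},
\[
|\dual{G,\lambda_{n_k}}|\ge\tfrac45-\tfrac1{100}-\sum_{j\ge k}\eta_j>\tfrac34.
\]
Extend $G$ to a $2$-Lipschitz function on $W$. Then $|\dual{G,\mu_{n_k}}|>\frac34-\frac2{10}$ for all $k$. This is impossible, since $(\mu_n)$ is weakly null.
\end{proof}

\begin{corollary}\label{c:lp}
If $1<q<p<\infty$, then $\ell_q$ is not isomorphic to a complemented subspace of $\F(\ell_p)$. Hence the spaces $\F(\ell_p)$, $1<p<\infty$, are mutually non-isomorphic.
\end{corollary}

\begin{proof}
By Pitt's theorem every operator from $\ell_p$ to $\ell_q$ is compact, so \eqref{e:H} holds. Apply Proposition~\ref{p:obstruction} with $T$ a singleton and $M=W$, and then Theorem~\ref{t:GK}.
\end{proof}

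\subsection{Construction of the spaces}
Fix a bijection $i:2^{<\omega}\to\N$. We choose $\gamma_b\in(0,1/3]$ and $N_b\in\N$ by induction on $i(b)$. First take $\gamma_b$ so small that $N_a^{\gamma_b}\le2$ for all earlier $a$. Then take $N_b$ so large that $N_b^{\gamma_b}/i(b)$ is at least $2$, and at least $N_a^{\gamma_a}$ for all earlier $a$. This ensures that
\begin{equation}\label{e:param}
1\le\min\{N_a,N_b\}^{\gamma_a}\le N_b^{\gamma_b}/i(b)\qquad\text{for all }a\ne b.
\end{equation}
Put $p_a=2/(1+\gamma_a)\in[3/2,2)$.

Let $\Sigma$ be the full tree on $2\times\omega$. Its nodes are the pairs $(b,s)\in2^{<\omega}\times\omega^{<\omega}$ with $|b|=|s|$. An \emph{$a$-chain} is a linearly ordered subset of $\Sigma$ with at most $N_a$ elements, all of whose first coordinates extend $a$. For finitely supported $x:\Sigma\to\R$ we define a norm of James tree type by
\[
\|x\|=\sup\Big(\sum_j\|x\one_{C_j}\|_{p_{a_j}}^2\Big)^{1/2}.
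\]
The supremum is over all finite families $(C_j,a_j)$ in which $C_j$ is an $a_j$-chain and the $C_j$ are pairwise disjoint. The unit vectors $(e_t)_{t\in\Sigma}$ form a normalized $1$-unconditional basis of the completion. For disjointly supported $x_1,\dots,x_n$,
\begin{equation}\label{e:estimates}
\Big(\sum_r\|x_r\|^2\Big)^{1/2}\le\Big\|\sum_rx_r\Big\|\le\Big(\sum_r\|x_r\|^{3/2}\Big)^{2/3}.
\end{equation}
The first inequality holds because subsets of $a$-chains are $a$-chains. The second follows from $p_a\ge3/2$ and the triangle inequality in $\ell_{4/3}$. Thus no normalized block sequence is equivalent to the basis of $c_0$ or of $\ell_1$, and the completion is reflexive by James's theorem.

For a tree $S\subset\Sigma$, let $X(S)$ be the closed span of $(e_t)_{t\in S}$. For $u\in2^\omega$, let $Y_u$ be the closed span of the vectors $e_n=e_{(u|n,0^n)}$, $n\in\omega$.

\subsection{Properties of the spaces}

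\begin{lemma}\label{l:tree}
Let $S\subset\Sigma$ be a tree and $u\in2^\omega$. Suppose that no $\beta\in\omega^\omega$ satisfies $(u|n,\beta|n)\in S$ for all $n$. Then $\|B^*e_n^*\|\to0$ for every operator $B:X(S)\to Y_u$.
\end{lemma}

\begin{proof}
Suppose that this fails for some $B$ with $\|B\|\le1$. The sequence $(B^*e_n^*)$ is weak$^*$ null. So there are $c>0$, integers $n_1<n_2<\cdots$, and unit vectors $x_l\in X(S)$ with finite disjoint supports, such that $\dual{e_{n_l}^*,Bx_l}\ge c$. For a finite set $L$ of indices,
\[
\sum_{l\in L}\dual{e_{n_l}^*,Bx_l}e_{n_l}=\E\Big[\Big(\sum_{l\in L}\eps_l\,e_{n_l}^*\otimes e_{n_l}\Big)B\Big(\sum_{l\in L}\eps_lx_l\Big)\Big].
\]
By unconditionality it follows that
\begin{equation}\label{e:lower}
c\,\Big\|\sum_{l\in L}e_{n_l}\Big\|\le\Big\|\sum_{l\in L}x_l\Big\|.
\end{equation}

Let $\Pi_t$ be the restriction to the nodes extending $t$. Passing to a subsequence, we may assume that $w(t)=\lim_l\|\Pi_tx_l\|^2$ exists for all $t\in S$. By \eqref{e:estimates}, $w(t)$ is at least the sum of the values of $w$ at the immediate successors of $t$. Let $H_k$ be the set of nodes of $S$ with first coordinate $u|k$, and put $w_k=\sum_{t\in H_k}w(t)\le1$.

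We claim that $w_k\to0$. For $t\in H=\bigcup_kH_k$, let $\bar w(t)$ be the decreasing limit, as $k\to\infty$, of the sum of $w$ over the nodes of $H_k$ extending $t$. By dominated convergence, $\bar w(t)$ equals the sum of $\bar w$ over the immediate successors of $t$ in $H$. At the root, $\bar w$ equals $\lim_kw_k$. If this limit were positive, following nodes with $\bar w>0$ would give an infinite branch of $H$, contrary to the hypothesis.

Fix $k\ge1$ and write $b=u|k$, $N=N_b$, $\gamma=\gamma_b$. We select $l_1<\dots<l_N$ inductively, with $n_{l_1}\ge k$. Let $F_r$ be the finite set of those $t\in H_k$ for which $\Pi_tx_{l_j}\ne0$ for some $j<r$. Take $l_r$ so large that
\[
\sum_{t\in F_r}\|\Pi_tx_{l_r}\|^2\le w_k+1/k.
\]
Put $y_r=\sum_{t\in F_r}\Pi_tx_{l_r}$, $z_r=x_{l_r}-y_r$ and $x=\sum_rx_{l_r}$. A non-empty $b$-chain in $S$ lies above a single node of $H_k$. By the choice of the sets $F_r$, it meets the support of at most one $z_r$.

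Consider a family $(C_j,a_j)$ as in the definition of the norm. We may assume that $C_j\subset S$. If $a_j\ne b$, then $C_j$ meets the supports of at most $\min\{N,N_{a_j}\}$ of the vectors $x_{l_r}$. H\"older's inequality and \eqref{e:param} give
\[
\sum_{j:\,a_j\ne b}\|x\one_{C_j}\|_{p_{a_j}}^2\le\frac{N^\gamma}{i(b)}\sum_r\sum_{j:\,a_j\ne b}\|x_{l_r}\one_{C_j}\|_{p_{a_j}}^2\le\frac{N^{1+\gamma}}{i(b)}.
\]
If $a_j=b$, we have instead
\[
\|x\one_{C_j}\|_{p_b}^2\le2N^\gamma\sum_r\|y_r\one_{C_j}\|_{p_b}^2+2\sum_r\|z_r\one_{C_j}\|_{p_b}^2.
\]
Grouping these chains according to the node of $H_k$ below them shows that $\sum_{j:\,a_j=b}\|y_r\one_{C_j}\|_{p_b}^2\le w_k+1/k$ for each $r$. Also $\|z_r\|\le1$, and $N\le N^{1+\gamma}/i(b)$ by \eqref{e:param}. Altogether,
\[
\|x\|^2\le N^{1+\gamma}\Big(\frac3{i(b)}+2w_k+\frac2k\Big).
\]
On the other hand, the support of $\sum_re_{n_{l_r}}$ is a $b$-chain with $N$ elements. So \eqref{e:lower} gives $\|x\|^2\ge c^2N^{1+\gamma}$. Hence $c^2\le3/i(u|k)+2w_k+2/k$ for every $k$, and the right-hand side tends to $0$. This is a contradiction.
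\end{proof}

Given an analytic equivalence relation $E$ on $2^\omega$, let $\mathcal T$ be as in Theorem~\ref{t:LR}. For $v\in2^\omega$ put
\[
S_v=\{(a,s)\in\Sigma:(a,v|n,s)\in\mathcal T,\text{ where }n=|a|\},\qquad X_v=X(S_v).
\]

\begin{lemma}\label{l:family}
Let $u,v\in2^\omega$.
\begin{enumerate}
\item $Y_u$ is complemented in $X_u$.
\item If $u\,E\,v$, then some bijection from $S_u$ onto $S_v$ induces an isomorphism from $X_u$ onto $X_v$.
\item If $u\,E\,v$ fails, then \eqref{e:H} holds for $X=X_v$ and $Y=Y_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{t:LR}(2), the basis of $Y_u$ is part of the basis of $X_u$. This gives (1). Assertion (3) follows from Theorem~\ref{t:LR}(1) and Lemma~\ref{l:tree}.

For (2), let $\beta$ witness $u\,E\,v$. By Theorem~\ref{t:LR}(3), the map $(a,s)\mapsto(a,s+\beta|n)$, where $n=|a|$, is an injection of $S_u$ into $S_v$. It preserves first coordinates, comparability and incomparability. So it induces an isometric embedding of $X_u$ into $X_v$. By symmetry there is a similar injection of $S_v$ into $S_u$. The Cantor--Schr\"oder--Bernstein construction gives a bijection that agrees with the first injection on one part of $S_u$, and with the inverse of the second on the remaining part. By unconditionality, the induced linear map and its inverse have norm at most $2$.
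\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:analytic}]
Coding $X_v$ by its finitely supported rational vectors shows that the family is Borel. If $u\,E\,v$, then $X_u\cong X_v$, and so $\F(X_u)\cong\F(X_v)$. Suppose that $u\,E\,v$ fails. By Lemma~\ref{l:family}(1) and Theorem~\ref{t:GK}, $\F(X_u)$ has a complemented copy of $Y_u$. By Lemma~\ref{l:family}(3) and Proposition~\ref{p:obstruction}, $\F(X_v)$ has none.
\end{proof}

\section{Countable complete discrete metric spaces}\label{s:discrete}

We can now strengthen Theorem~\ref{t:BLP} and its consequence for the number of isomorphism classes.

\begin{theorem}\label{t:discrete}
Let $\xi<\omega_1$ and let $E$ be a Borel equivalence relation on $2^\omega$. There is a Borel family $(M_u)_{u\in2^\omega}$ of countable complete discrete metric spaces such that $D(\F(M_u))>\xi$ for every $u$, and
\[
u\,E\,v\iff\F(M_u)\cong\F(M_v).
\]
\end{theorem}

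Free spaces over countable complete spaces have the Schur property, so they contain no copy of $Y_u$. We therefore distinguish them indirectly, by comparison with spaces built on ill-founded trees.

\subsection{Construction of the spaces}
Let $S_u$ and $X_u$ be associated with $E$ as above. Let $\Gamma_u\subset X_u$ be the set of finitely supported vectors with integer coordinates. For a tree $\tau$ on $\omega$, put
\[
L(u,\tau)=\{(x,t):t\in\tau,\ x\in2^{-|t|}\Gamma_u\}\subset X_u\times\omega^{\le\omega},
\]
with base point $(0,\emptyset)$. Let $M(u,\tau)$ be the $\ell_1$-sum of $L(u,\tau)$ and the space $D_\xi$ of Theorem~\ref{t:BLP}. All the spaces $M(u,\tau)$ are infinite subsets of one countable metric space. Membership of each point is a Borel condition on $(u,\tau)$, so the family is Borel.

\subsection{Properties of the spaces}

\begin{proposition}\label{p:discrete}
Let $u,v\in2^\omega$ and let $\tau$ be a tree on $\omega$.
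\begin{enumerate}
\item $M(u,\tau)$ is countable and discrete. It is complete if $\tau$ is well-founded.
\item If $u\,E\,v$, then $\F(M(u,\tau))\cong\F(M(v,\tau))$.
\item If $\tau$ is ill-founded, then the converse of {\rm(2)} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
A point $(x,t)$ is at distance at least $2^{-|t|}$ from all other points of $L(u,\tau)$, so this space is discrete. Consider a Cauchy sequence $(x_l,t_l)$ in it. If $(t_l)$ is eventually constant, then so is $(x_l)$. Otherwise $(t_l)$ converges to an element of $[\tau]$. Conversely, the sets $2^{-k}\Gamma_u$ increase with $k$ and their union is dense in $X_u$. So the completion of $M(u,\tau)$ is
\begin{equation}\label{e:completion}
M(u,\tau)\cup(X_u\times[\tau]).
\end{equation}
This proves (1).

If $u\,E\,v$, the isomorphism of Lemma~\ref{l:family}(2) maps $\Gamma_u$ onto $\Gamma_v$. It therefore induces a bi-Lipschitz bijection between $M(u,\tau)$ and $M(v,\tau)$, which proves (2).

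For (3), fix $\beta\in[\tau]$ and suppose that $u\,E\,v$ fails. Sending $(x,t)$ to $(x,\beta)$ and all of $D_\xi$ to $(0,\beta)$ defines a Lipschitz retraction of the space \eqref{e:completion} onto $X_u\times\{\beta\}$. Hence $\F(M(u,\tau))$ has a complemented copy of $\F(X_u)$, and therefore of $Y_u$. On the other hand, by Lemma~\ref{l:family}(3), Proposition~\ref{p:obstruction} applies to the completion of $M(v,\tau)$, with $X=X_v$, $Y=Y_u$ and $T=[\tau]$. So $\F(M(v,\tau))$ has no complemented copy of $Y_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:discrete}]
Let $\mathcal B$ be the set of trees $\tau$ for which there exist $u,v\in2^\omega$ with
\[
(u,v)\notin E\qquad\text{and}\qquad\F(M(u,\tau))\cong\F(M(v,\tau)).
\]
Since $E$ is Borel and isomorphism is analytic, $\mathcal B$ is analytic. By Proposition~\ref{p:discrete}(3), all its members are well-founded. The set of well-founded trees is not analytic \cite[Section 27.A]{Kechris}, so there is a well-founded tree $\tau\notin\mathcal B$.

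Put $M_u=M(u,\tau)$. By Proposition~\ref{p:discrete}(1), these spaces are countable, complete and discrete. The required equivalence follows from Proposition~\ref{p:discrete}(2) and from $\tau\notin\mathcal B$. Finally, $M_u$ contains $D_\xi$, so $D(\F(M_u))>\xi$.
\end{proof}

\subsection{Applications}
Taking for $E$ the equality relation gives the exact number of classes.

\begin{corollary}
For every $\xi<\omega_1$, the free spaces over countable complete discrete metric spaces with dentability index greater than $\xi$ form exactly $2^{\aleph_0}$ isomorphism classes.
\end{corollary}

\begin{remark}\label{r:open}
The analyticity of $\mathcal B$ relies on the complement of $E$ being analytic. So the proof of Theorem~\ref{t:discrete} does not extend to non-Borel relations. We leave open whether every analytic equivalence relation is Borel reducible to isomorphism of free spaces over countable complete discrete metric spaces.
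\end{remark}

\end{document}
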